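# Complete integrability of the Benjamin–Ono equation on the line at the scaling-critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global action–angle coordinates for the Benjamin–Ono (BO) equation on the line, at the regularity left invariant by scaling. The phase space is $H^{1/2}(\mathbb R,\mathbb R)$, parametrized by the logarithm of the Bock–Kruskal variable. It is mapped homeomorphically onto all the scattering data for which the generating function of the BO hierarchy is finite, and the flow becomes linear. This yields such coordinates on $H^s(\mathbb R,\mathbb R)$ for every $s>-\frac12$, which is the optimal range. On a dense union of invariant manifolds, carrying both solitons and radiation, the coordinates are real analytic and symplectic after a constant phase is adjusted. These results extend those of Sun for multi-solitons and of Frank–Read for $L^2$ data.

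**Keywords.** Benjamin–Ono equation, action–angle coordinates, critical regularity, Bock–Kruskal transformation, inverse spectral transform

## 1 Introduction

We consider real solutions of the BO equation
$$\partial_tu=\partial_x|\mathrm D|u-\partial_x(u^2),\qquad (t,x)\in\mathbb R\times\mathbb R,\quad \mathrm D=-i\partial_x.\tag{1.1}$$
Its critical Sobolev exponent is $-\frac12$, and it has a continuous global flow on $H^s=H^s(\mathbb R,\mathbb R)$ for every $s>-\frac12$ [KLV]. Its Lax operator is $L_u=\mathrm D-\Pi(u\,\cdot)$, where $\Pi$ is the orthogonal projector onto the Hardy space $L^2_+$.

Sun [S] proved that the manifold $\mathcal U_N$ of $N$-solitons has real analytic symplectic coordinates $(2\pi\lambda_j,\gamma_j)$ in which the flow is linear. Here the $\lambda_j$ are the eigenvalues of $L_u$. Frank and Read [FR] recently linearized the flow by a homeomorphism defined on all of $L^2$. Our aim is to gain the remaining half derivative.

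**Definition 1.1.** A *datum* $d=(\beta,(\lambda_j,\gamma_j)_j)$ consists of a function $\beta:(0,\infty)\to\mathbb C$, an empty, finite or infinite summable sequence $\lambda_1<\lambda_2<\dots<0$, and real numbers $\gamma_j$. Finite sequences $(\lambda_j)$ are completed by zeros.

For $s\ge-\frac12$, $\mathcal D^s$ is the set of data with $(1+\lambda)^s\beta\in L^2$. It carries the metrizable topology of convergence of $(1+\lambda)^s\beta$ in $L^2$, of $(\lambda_j)$ in $\ell^1$, and of $\gamma_j$ whenever the limit of $\lambda_j$ is negative. We put $\mathcal D=\mathcal D^{-1/2}$ and $\mathcal D_\kappa=\{d\in\mathcal D:\lambda_1>-\kappa\}$ for $\kappa>0$. The linear flow and the generating function are
$$\mathcal T_td=\big(e^{it\lambda^2}\beta,(\lambda_j,\gamma_j-2t\lambda_j)_j\big),\qquad \mathcal H_\kappa(d)=\frac1{2\pi}\int_0^\infty\frac{|\beta|^2\,d\lambda}{\lambda+\kappa}+\sum_j\frac{2\pi|\lambda_j|}{\lambda_j+\kappa}.$$

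To describe the critical phase space, write $\psi^\sharp(x,x')=\psi(x')-\psi(x)$ and $d\mathfrak m=\frac{dx\,dx'}{2\pi(x-x')^2}$. For $\psi\in H^{1/2}$ set
$$\mathcal B_\kappa(\psi)=|\mathrm D|\psi-\int\frac{e^{\psi^\sharp}-1-\psi^\sharp}{2\pi(x-x')^2}\,dx'+\kappa(1-e^{-\psi})\ \in H^{-1/2}+L^1,$$
$$\mathcal E_\kappa(\psi)=\int(\cosh\psi^\sharp-1)\,d\mathfrak m+\kappa\int(e^{-\psi}-1+\psi)\,dx .$$
For $\psi\in H^1$, the relation $u=\mathcal B_\kappa(\psi)$ is the Bock–Kruskal transformation [BK],
$$u=\tfrac12|\mathrm D|\psi+\tfrac12e^{-\psi}|\mathrm D|e^\psi+\kappa(1-e^{-\psi}).\tag{1.2}$$
It is a bijection from $H^1$ onto $\{u\in L^2:\inf\operatorname{spec}L_u>-\kappa\}$ (Proposition 2.4). We denote the inverse of this bijection by $\mathcal B_\kappa^{-1}$.

**Theorem 1.** *For every $\kappa>0$ there is a homeomorphism $\Phi_\kappa:H^{1/2}\to\mathcal D_\kappa$ with the following properties.*

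*(a) $\mathcal E_\kappa=\mathcal H_\kappa\circ\Phi_\kappa$.*

*(b) For $u\in L^2$, the datum $\Phi(u)=\Phi_\kappa(\mathcal B_\kappa^{-1}u)$ does not depend on the admissible $\kappa$. On $\mathcal U_N$, we have $\beta=0$ and $(2\pi\lambda_j,\gamma_j)$ are the coordinates of [S].*

*(c) $\Phi(u(t))=\mathcal T_t\Phi(u(0))$ along the $L^2$ flow of (1.1).*

*In particular the BO flow, written in the variable $\psi$, extends uniquely to a jointly continuous global flow on $H^{1/2}$.*

**Theorem 2.** *For every $s>-\frac12$, $\Phi$ extends or restricts to a homeomorphism $H^s\to\mathcal D^s$ conjugating the BO flow to $\mathcal T_t$. This fails for $s=-\frac12$, because $\lambda_1$ is unbounded on $\{u\in L^2:\|u\|_{H^{-1/2}}\le\varepsilon\}$ for every $\varepsilon>0$.*

Let $\mathcal D_N^{\rm reg}$ be the set of data with exactly $N<\infty$ eigenvalues and $\beta\in C_c^\infty(0,\infty)$. We call these data *regular*. The invariant sets $\mathcal M_N=\Phi^{-1}(\mathcal D^{\rm reg}_N)\supset\mathcal U_N$ have dense union in every $H^s$, $s>-\frac12$. Define
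$$\omega(h_1,h_2)=\frac12\iint\operatorname{sign}(x-x')h_1(x)h_2(x')\,dx\,dx',$$
which extends the symplectic form of [S] to $L^1$, and
$$\omega_{\rm can}=2\pi\sum_jd\lambda_j\wedge d\gamma_j+\frac1\pi\int_0^\infty d\operatorname{Re}\beta(\lambda)\wedge d\operatorname{Im}\beta(\lambda)\,\frac{d\lambda}\lambda .$$

**Theorem 3.** *There is a bijection $\Psi:\mathcal D_N^{\rm reg}\to\mathcal M_N$ conjugating $\mathcal T_t$ to the BO flow, such that $\Phi\circ\Psi$ only multiplies $\beta$ by a unimodular constant depending on the datum. When $\beta$ is supported in a fixed compact interval and measured in the $H^2$ norm, $\Psi$ is real analytic with values in $(1+x^2)^{-1}L^\infty$. Moreover $\Psi^*\omega=\omega_{\rm can}$.*

**Remark 1.2.** The setting of [S] is the slice $\beta=0$ of Theorem 3. On the whole phase space we prove only continuity. Smoothness is not to be expected there, since the flow map is not $C^2$ on any $H^s$ [MST]. At the critical regularity the state is $\psi$, and we do not claim that the distribution $\mathcal B_\kappa(\psi)$ determines it.

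### 1.1 Notation

We write $\hat g(\xi)=\int ge^{-ix\xi}dx$, $\langle g,h\rangle=\int g\bar h$ and $H^s_+$ for the Sobolev spaces of complex functions with nonnegative frequencies. For $z\in\mathbb C_+$, the kernel $K_z(x)=\frac i{2\pi(x-\bar z)}$ satisfies $\langle g,K_z\rangle=g(z)$ on $L^2_+$. For $|\vartheta|=1$, the datum $\vartheta\cdot d$ is obtained by replacing $\beta$ with $\vartheta\beta$.

The operator $G$ on $L^2_+$ is defined by $\widehat{Gg}=i\hat g'$ on $\mathbf D(G)=\{g:\hat g\in H^1(0,\infty)\}$, and $I(g)=\hat g(0^+)$. Then $G^*=G|_{\ker I}$, $GK_z=\bar zK_z$, $I(K_z)=1$, and
$$((G-z)g)(z)=\frac{I(g)}{2\pi i},\qquad \langle Gg,h\rangle-\langle g,Gh\rangle=-\frac i{2\pi}I(g)\overline{I(h)}.\tag{1.3}$$
For real $u\in L^2$, $L_u$ is self-adjoint with domain $H^1_+$, is bounded below, and has essential spectrum $[0,\infty)$ [S, Proposition 2.2].

We also use the Helffer–Sjöstrand formula. If $F\in C_c^\infty(\mathbb R)$ and $\tilde F$ is a compactly supported almost analytic extension, then
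$$F(\lambda)=\frac1\pi\int_{\mathbb C}\frac{\bar\partial\tilde F(k)}{\lambda-k}\,dA(k).\tag{1.4}$$

### 1.2 Organization of this paper

Section 2 constructs a Lax operator for every $\psi\in H^{1/2}$ and proves the identity (2.3), on which the spectral theory rests. Section 3 defines the scattering data and Section 4 solves the inverse problem. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6. Each section opens with its statements, and the proofs follow in subsections.

### 1.3 Related work

The inverse scattering equations for (1.1) are due to Fokas–Ablowitz [FA]. Coifman–Wickerhauser [CW] treated small decaying data, and Wu [W1, W2] treated the direct problem in weighted spaces. For $s>-\frac12$, Wu's eigenfunction identity is proved in [BKV], and absolute continuity of the positive spectrum in [PT1]. Infinite multi-solitons are studied in [GG, PT2], and soliton resolution in [GGM, PT1, FR].

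The closest earlier result is [FR, Theorem A]. Up to conventions for the data, it is the case $s=0$ of Theorem 2. We share its plan of solving the inverse problem for regular data and then using compactness. The choice of a reference time in Section 5.2 also appears there. The construction in [FR] uses the gauge $\exp(i\int_0^xu)$ and pointwise high-energy limits of Jost solutions. These are unavailable in our class, and our proofs do not rely on [FR]. To our knowledge, Theorem 1, Theorem 2 for $-\frac12<s<0$, and Theorem 3 for $\beta\neq0$ are new.

On the torus, Birkhoff coordinates are known in $L^2$ [GK], in $H^s$ for $s>-\frac12$, where the threshold is also shown to be sharp [GKT], and in a logarithmic refinement of $H^{-1/2}$ [GT].

The link between (1.2) and $(L_u+\kappa)^{-1}\Pi u$ comes from [KLV]. The form (2.1) is a weighted Dirichlet integral of the type studied in [RiS]. Formula (2.2) develops commutator identities of [S, GG]. The reflection argument of Section 6.3 is that of [S].

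## 2 The Lax operator

Fix $\kappa>0$. For $\psi\in H^{1/2}$ put $\phi=\Pi\psi$, $f=e^\phi$ and $m=f-1$, so that $|f|^2=e^\psi$.

**Proposition 2.1.** *(a) The maps $\mathcal B_\kappa$, $\mathcal E_\kappa$ and $\psi\mapsto f^{\pm1}-1\in L^2_+\cap L^4$ are Lipschitz on bounded subsets of $H^{1/2}$.*

*(b) $\|\psi\|_{H^{1/2}}^2\le C_\kappa(\mathcal E_\kappa+\mathcal E_\kappa^{3/2})$.*

*(c) If $\psi_n\rightharpoonup\psi$ and $\mathcal E_\kappa(\psi_n)\to\mathcal E_\kappa(\psi)$, then $\psi_n\to\psi$ in $H^{1/2}$.*

Let $\Pi_\eta$ be the projector onto frequencies larger than $\eta$. Define
$$q(fh)=\int_0^\infty\|f\,\Pi_\eta h\|_2^2\,d\eta+\kappa\|h\|_2^2\tag{2.1}$$
on the set $Q$ of products $fh$, with $h\in L^2_+$, for which this is finite.

**Proposition 2.2.** *The form $q$ is densely defined and closed in $L^2_+$, and $q\ge c\|\cdot\|_2^2$ with $c>0$ uniform for bounded $\psi$. Denote its self-adjoint operator by $L+\kappa$.*

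*(a) $m\in Q$ and $q(m)=\mathcal E_\kappa(\psi)$.*

*(b) If $\psi_n\rightharpoonup\psi$, then $m_n\rightharpoonup m$ in $L^2$ and $L_n\to L$ in the strong resolvent sense.*

*(c) If $\psi\in H^1$ and $u=\mathcal B_\kappa(\psi)$, then $L=L_u$ and $(L+\kappa)m=\Pi u$.*

For $k$ in the resolvent set put
$$R_k=(L-k)^{-1},\qquad m_k=(L+\kappa)R_km,\qquad W_z(k)=1+m_k(z).$$

**Proposition 2.3.** *Let $k\in\mathbb C\setminus(-\kappa,\infty)$ and $g\in\mathbf D(G)$. Then $R_kg\in\mathbf D(G)$ and*
$$I(R_kg)=-\frac{I(g)+\langle g,m_{\bar k}\rangle}k,\qquad GR_kg=R_kGg-iR_k^2g+\frac i{2\pi}I(R_kg)\,m_k.\tag{2.2}$$
*For all $z,z'\in\mathbb C_+$,*
$$W_z(k)\overline{W_{z'}(\bar k)}+2\pi k\big(\partial_k-i(z-\bar z')\big)\langle R_kK_{z'},K_z\rangle=0.\tag{2.3}$$

**Proposition 2.4.** *$\mathcal B_\kappa$ is a bijection from $H^1$ onto $\{u\in L^2:\inf\operatorname{spec}L_u>-\kappa\}$.*

### 2.1 Exponential estimates

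*Proof of Proposition 2.1.* We first show that, for complex $g$ and $2\le p<\infty$,
$$\|g\|_p+\|g^\sharp\|_{L^p(\mathfrak m)}\le C\sqrt p\,\|g\|_{H^{1/2}}.\tag{2.4}$$
For $p=2$ we have $\|g^\sharp\|^2_{L^2(\mathfrak m)}=\langle|\mathrm D|g,g\rangle$. For $p>2$ let $\frac1r=\frac12-\frac1p$. The Hausdorff–Young and Hölder inequalities bound the first term, since $\int(1+|\xi|)^{-r/2}d\xi\le p$.

For the second term put $\theta(\xi)=\min(|\xi|^{1/2},|\xi|^{-1/(2p)})$ and $A(t)=\||\xi|^{1/2}\theta(t\xi)\hat g\|_2$. The same inequalities give
$$\|g(\cdot+t)-g\|_p\le CA(t)\Big\|\frac{\min(1,|t\xi|)}{|\xi|^{1/2}\theta(t\xi)}\Big\|_r\le C\sqrt p\,|t|^{1/p}A(t).$$
Since $A\le C\|g\|_{H^{1/2}}$ and $\int A^2\,dt/|t|\le Cp\|g\|^2_{H^{1/2}}$, (2.4) follows.

By (2.4), the power series of $e^g-1$ in $L^p$, of $e^g-1-g$ in $L^1$, and of their analogues for $g^\sharp$ in $L^p(\mathfrak m)$ and $L^1(\mathfrak m)$ have infinite radius of convergence. This proves (a).

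Let $j(t)=e^{-t}-1+t$. Then $\mathcal E_\kappa\ge\frac12\langle|\mathrm D|\psi,\psi\rangle+\kappa\int j(\psi)$. Moreover $t^2\le Cj(t)$ for $t\le1$, and $t\le Cj(t)$ for $t\ge1$. Using $\|\psi\|_4^4\le C\|\psi\|_2^2\langle|\mathrm D|\psi,\psi\rangle$, we obtain
$$\|\psi\|_2^2\le C\mathcal E_\kappa+\Big(\int_{\psi>1}\psi\Big)^{2/3}\|\psi\|_4^{4/3}\le C\mathcal E_\kappa\big(1+\|\psi\|_2^{2/3}\big).$$
This gives (b).

For (c), split $\mathcal E_\kappa$ into $\frac12\langle|\mathrm D|\psi,\psi\rangle$, $\kappa\int j(\psi)$ and the remainder. Each part is convex and continuous, hence weakly lower semicontinuous, so each part converges. Thus $\psi_n\to\psi$ in $\dot H^{1/2}$ and in $L^4$. Since $\psi_n^2\le C(j(\psi_n)+\psi_n^4)$, generalized dominated convergence gives convergence in $L^2$. ∎

### 2.2 The ground state representation

*Proof of Proposition 2.2.* For $\eta\le1$, Bernstein's inequality gives
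$$\|fh\|_2\le\|f\Pi_\eta h\|_2+(1+\|m\|_2)\|h\|_2.$$
Averaging in $\eta$ gives the lower bound for $q$. Since $fh=h+mh$ has nonnegative frequencies, $Q\subset L^2_+$. Closedness follows from Fatou's lemma.

The products $fh$ with $h$ band-limited form a core. Indeed,
$$q(f\Pi_Mh)=M\|f\Pi_Mh\|_2^2+\int_M^\infty\|f\Pi_\eta h\|_2^2\,d\eta+\kappa\|\Pi_Mh\|_2^2$$
tends to $0$ along some sequence $M\to\infty$. A function $g\in L^2_+$ orthogonal to this core is orthogonal to $fh$ for all $h\in L^2_+\cap L^4$. Taking $h=K_z/f$ gives $g=0$, so $Q$ is dense.

For $h\in H^1_+$ we have $\frac{h(x')-h(x)}{x'-x}=i\int_0^\infty e^{i\eta(x'-x)}\Pi_\eta h(x)\,d\eta$. Plancherel's theorem and the identity $2\min(\xi,\xi')=\xi+\xi'-|\xi-\xi'|$ give
$$\int\frac{|h^\sharp|^2\,dx'}{2\pi(x-x')^2}=\int_0^\infty|\Pi_\eta h(x)|^2d\eta=\operatorname{Re}(\bar h\mathrm Dh)-\tfrac12|\mathrm D||h|^2.\tag{2.5}$$

(a) Write $m=fh$ with $h=1-1/f$. For $\psi\in H^1$, (2.5) gives
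$$q(m)=\|e^{-\phi^\sharp}-1\|^2_{L^2(\mathfrak m)}+\kappa\|e^{-\phi}-1\|_2^2 .$$
Use $|e^t-1|^2=(e^{t+\bar t}-1-t-\bar t)-2\operatorname{Re}(e^t-1-t)$. The functions $e^{-\phi}-1+\phi$ and $x'\mapsto(e^{-\phi^\sharp}-1+\phi^\sharp)/(x-x')^2$ are products of two elements of $L^2_+$, so they have integral zero. Hence $q(m)=\mathcal E_\kappa(\psi)$.

In general, take $\psi_n\in H^1$ converging to $\psi$. By (2.5), applied at each $x$ to $f_n(x)h_n-f_l(x)h_l$,
$$\|f_n\Pi_\eta h_n-f_l\Pi_\eta h_l\|_{L^2(d\eta\,dx)}=\|e^{-\phi_n^\sharp}-e^{-\phi_l^\sharp}\|_{L^2(\mathfrak m)}\to0 .$$
So the identity passes to the limit.

(b) By Rellich's theorem and Proposition 2.1(a), $m_n\to m$ in $L^2_{\rm loc}$ and $m_n$ is bounded in $L^2$. Let $g_n\rightharpoonup g$ and write $(L_n+\kappa)^{-1}g_n=f_nh_n$. Then $q_n(f_nh_n)$ is bounded. Along a subsequence $h_n\rightharpoonup h$, so $f_nh_n\rightharpoonup fh$ in $L^2$ and $f_n\Pi_\eta h_n\rightharpoonup f\Pi_\eta h$ in $L^2(d\eta\,dx)$.

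For a fixed band-limited $h'$, both $f_nh'$ and $f_n\Pi_\eta h'$ converge strongly. Therefore $q(fh,fh')=\langle g,fh'\rangle$, which means $fh=(L+\kappa)^{-1}g$.

We have shown that $g_n\rightharpoonup g$ implies $(L_n+\kappa)^{-1}g_n\rightharpoonup(L+\kappa)^{-1}g$. Applying this twice gives $\|(L_n+\kappa)^{-1}g\|_2\to\|(L+\kappa)^{-1}g\|_2$, and so the resolvents converge strongly.

(c) Here $u\in L^2$ and $fH^1_+=H^1_+$, which is a core for $q$ and for the form of $L_u$. Equation (1.2) reads
$$ue^\psi=\operatorname{Re}(\bar f\mathrm Df)+\tfrac12|\mathrm D|e^\psi+\kappa(e^\psi-1).$$
Together with (2.5), it gives, for $h\in H^1_+$,
$$\langle(L_u+\kappa)fh,fh\rangle=\int e^\psi\big(\operatorname{Re}(\bar h\mathrm Dh)-\tfrac12|\mathrm D||h|^2\big)+\kappa\|h\|_2^2=q(fh).$$
It also gives
$$uf-\mathrm Df-\kappa m=\frac{(|\mathrm D|-\mathrm D)e^\psi}{2\bar f}+\kappa\Big(1-\frac1{\bar f}\Big).$$
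The right side is annihilated by $\Pi$, so $(L_u+\kappa)m=\Pi u$. ∎

### 2.3 The action of the shift semigroup

*Proof of Proposition 2.3.* First let $L=L_u$ and $m_k=R_k\Pi u$, for any real $u\in L^2$ with $\inf\operatorname{spec}L_u>-\kappa$. The function $h=R_kg$ satisfies $(\xi-k)\hat h=\hat g+\widehat{uh}$ for $\xi>0$. So $\hat h$ is continuous at $0^+$, with the value stated in (2.2).

Define $h_\eta\in L^2_+$ by $\hat h_\eta(\xi)=\hat h(\xi+\eta)$ for $\xi>0$. Translating the equation gives
$$h_\eta=R_{k-\eta}\Big(g_\eta+\frac1{2\pi}\int_0^\eta\hat h(\xi)\,(\Pi u)_{\eta-\xi}\,d\xi\Big).$$
The right side is differentiable at $\eta=0^+$, and the generator of this translation semigroup is $-iG$. This proves (2.2) for $L_u$. The general case follows by approximating $\psi$, using Proposition 2.2 and the closedness of $G$.

Now take $g=K_{z'}$, so that $I(R_kg)=-\overline{W_{z'}(\bar k)}/k$. Evaluating (2.2) at $z$ with the help of (1.3) gives (2.3). ∎

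*Proof of Proposition 2.4.* By Proposition 2.2(c), the map takes values in the stated set and is injective.

Let $u$ belong to that set, and put $R=(L_u+\kappa)^{-1}$ and $f=1+R\Pi u\in1+H^1_+$. We have just proved (2.3) for such $u$. At $k=-\kappa$ it gives $|f(z)|^2\ge2\pi\kappa\|RK_z\|_2^2$. Moreover, for $z=x+iy$,
$$\frac1{2\pi(1+y)}=|\langle(L_u+\kappa)K_{x+i},RK_z\rangle|\le C\|RK_z\|_2 .$$
So $f$ has no zero in $\overline{\mathbb C_+}$. As $f\to1$ at infinity, $\log f\in H^1_+$.

Put $u'=\mathcal B_\kappa(\log|f|^2)$. By Proposition 2.2(c), $\Pi((u-u')f)=0$. The real function $(u-u')|f|^2$ then has only nonpositive frequencies, so $u=u'$. ∎

## 3 The scattering data

Let $E$ be the spectral resolution of $L$, and introduce the measures
$$\mu_{z,z'}=\langle EK_{z'},K_z\rangle,\qquad\nu_z=(\lambda+\kappa)\langle Em,K_z\rangle,\qquad\sigma=(\lambda+\kappa)^2\langle Em,m\rangle .$$
Then $W_z(k)=1+\int\frac{d\nu_z}{\lambda-k}$ and $\int\frac{d\sigma}{\lambda+\kappa}=\mathcal E_\kappa(\psi)$. We allow $0$ to be an eigenvalue of $L$.

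**Proposition 3.1.** *The measure $\sigma$ has no atom in $[0,\infty)$. The negative spectrum of $L$ consists of simple eigenvalues $\lambda_1<\lambda_2<\cdots$, which can accumulate only at $0$. We have $\sigma\{\lambda_j\}=b_j^2$, where $b_j=\sqrt{2\pi|\lambda_j|}$. There are unit eigenfunctions $\varphi_j\in\mathbf D(G)$ such that, with $\gamma_j=\operatorname{Re}\langle G\varphi_j,\varphi_j\rangle$,*
$$W_z(k)=b_j\varphi_j(z)\Big(\frac1{\lambda_j-k}-i(z-\gamma_j)+\frac1{2|\lambda_j|}\Big)+O(k-\lambda_j).\tag{3.1}$$

**Proposition 3.2.** *On $(0,\infty)$, $W_z$ has boundary values in $L^2_{\rm loc}$ from both sides. Let $w_z$ be their mean. There exist $\beta\in L^2_{\rm loc}(0,\infty)$ and $a_z\in W^{1,1}_{\rm loc}(0,\infty)$, for $z\in\mathbb C_+$, such that on $(0,\infty)$*
$$d\mu_{z,z'}=a_z\bar a_{z'}\frac{d\lambda}{2\pi},\qquad d\nu_z=\beta a_z\frac{d\lambda}{2\pi},\tag{3.2}$$
$$a_z'=iza_z-\frac{\bar\beta\,w_z}{2\pi\lambda}.\tag{3.3}$$
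*They are unique up to $(a,\beta)\mapsto(\bar\vartheta a,\vartheta\beta)$ with a unimodular constant $\vartheta$. Moreover $d\sigma=|\beta|^2d\lambda/2\pi$ on $(0,\infty)$.*

We call such a pair $(a,\beta)$ a *frame* of $\psi$, and $d=(\beta,(\lambda_j,\gamma_j)_j)$ its datum. It follows that
$$d\in\mathcal D_\kappa,\qquad\mathcal H_\kappa(d)=\mathcal E_\kappa(\psi).\tag{3.4}$$

**Proposition 3.3.** *Let $\psi_n\rightharpoonup\psi$, with frames $(a^n,\beta_n)$. Suppose that $\psi_n\to\psi$ strongly, or that $\beta_n$ converges in $L^2_{\rm loc}$. Then a subsequence of the frames converges in $L^2_{\rm loc}$ to a frame of $\psi$.*

### 3.1 Spectral analysis I: the eigenvalues

*Proof of Proposition 3.1.* For real $\lambda$, multiply (2.3) by $(\lambda-k)^2$ and let $k=\lambda+i\varepsilon\to\lambda$. This gives
$$\nu_z\{\lambda\}\overline{\nu_{z'}\{\lambda\}}=-2\pi\lambda\,\mu_{z,z'}\{\lambda\}.$$
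Equivalently, $g=(\lambda+\kappa)E\{\lambda\}m$ satisfies $\langle\cdot,g\rangle g=-2\pi\lambda E\{\lambda\}$. This proves the assertions on atoms and on simplicity.

For $\psi\in H^1$ the negative spectrum is discrete, so $E(-\infty,-\varepsilon)$ has rank at most $\kappa\mathcal E_\kappa/(2\pi\varepsilon)$. This bound passes to strong resolvent limits, hence holds for every $\psi$.

Put $\varphi_j=g/b_j$ and write $W_z(k)=\frac{b_j\varphi_j(z)}{\lambda_j-k}+V(z)+O(k-\lambda_j)$. The simple pole of (2.3) shows that $\tilde V=V/b_j-(\frac1{2|\lambda_j|}-iz)\varphi_j$ satisfies
$$\varphi_j(z)\overline{\tilde V(z')}+\tilde V(z)\overline{\varphi_j(z')}=0.$$
Hence $\tilde V=i\gamma_j\varphi_j$ with $\gamma_j$ real, which is (3.1).

Finally, $V-1$ lies in $L^2_+$ and is orthogonal to $\varphi_j$. Thus $\varphi_j\in\mathbf D(G)$, $V-1=-ib_j(G-\gamma_j+\frac i{2|\lambda_j|})\varphi_j$, and $\gamma_j=\operatorname{Re}\langle G\varphi_j,\varphi_j\rangle$. ∎

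### 3.2 Spectral analysis II: the positive spectrum

**Lemma 3.4.** *Let $\mu,\sigma\ge0$ and $\nu$ be measures on $\mathbb R$ with $|\nu(S)|^2\le\mu(S)\sigma(S)$ for bounded Borel sets $S$. Let $c\in\mathbb C$ and $y>0$, and assume*
$$|c|+y+\mu(\mathbb R)+\int\frac{d\sigma}{1+\lambda^2}\le M.$$
*With $W(k)=c+\int\frac{d\nu}{\lambda-k}$, suppose that*
$$W(k)\overline{W(\bar k)}+2\pi k(\partial_k+2y)\int\frac{d\mu}{\lambda-k}$$
*is holomorphic across $(0,\infty)$. Let $J\subset(0,\infty)$ be a compact interval with $\sigma(J)\le\frac12\min J$. Then $\chi^2\mu\le C(\chi,J,M)\,d\lambda$ for every real $\chi\in C_c^\infty(J)$.*

*Proof.* Write $F[\lambda,\lambda']=\frac{F(\lambda)-F(\lambda')}{\lambda-\lambda'}$. For real $F\in C_c^\infty(0,\infty)$, integrate the holomorphic function against $\bar\partial\tilde F$. By (1.4),
$$2\operatorname{Re}\Big(\bar c\int F\,d\nu\Big)-\iint F[\lambda,\lambda']\,d\nu\,d\bar\nu=2\pi\int\big((\lambda F)'-2y\lambda F\big)d\mu .$$
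Take $F=\chi^2\Theta$ with $\Theta(\lambda)=\arctan\frac{\lambda-t}\varepsilon$. Then $\Theta'=\pi P_\varepsilon(\lambda-t)$, where $P_\varepsilon$ is the Poisson kernel, and
$$F[\lambda,\lambda']=\chi(\lambda)\chi(\lambda')\Theta[\lambda,\lambda']+\chi[\lambda,\lambda']\big((\chi\Theta)(\lambda)+(\chi\Theta)(\lambda')\big).$$
The last term is $O((1+|\lambda|)^{-1}(1+|\lambda'|)^{-1})$, uniformly in $t$ and $\varepsilon$.

Put $C_\pm(t')=\int\frac{\chi\,d\nu}{\lambda-t'\mp i\varepsilon}$. The first term contributes $\int_{-\infty}^t\operatorname{Im}(C_+\overline{C_-})\,dt'$ to the double integral. The functions $C_\pm$ are orthogonal in $L^2$, and their difference is $2\pi iP_\varepsilon*(\chi\nu)$.

Let $M_\varepsilon=\sup P_\varepsilon*(\chi^2\mu)<\infty$. By the Cauchy–Schwarz inequality,
$$2\pi^2(\min J)M_\varepsilon\le C+2\pi^2\|P_\varepsilon*(\chi\nu)\|_2^2\le C+2\pi^2\sigma(J)M_\varepsilon .$$
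So $M_\varepsilon$ is bounded independently of $\varepsilon$. ∎

*Proof of Proposition 3.2.* **Step I: densities.** Since $\sigma$ has no positive atom, (2.3) and Lemma 3.4 apply near every positive energy. Thus $d\mu_{z,z'}=\rho_{z,z'}\,d\lambda/2\pi$ with $\rho_{z,z'}$ locally bounded. The $K_z$ are total, so the positive spectrum is absolutely continuous.

Consequently $d\nu_z=r_z\,d\lambda/2\pi$ with $r_z\in L^2_{\rm loc}$, and $W_z(\lambda\pm i\varepsilon)\to w_z\pm\frac i2r_z$ in $L^2_{\rm loc}$. The jump of (2.3) is
$$\big(\partial_\lambda-i(z-\bar z')\big)\rho_{z,z'}=-\frac{r_z\bar w_{z'}+w_z\bar r_{z'}}{2\pi\lambda}.\tag{3.5}$$
Hence $\rho_{z,z'}\in W^{1,1}_{\rm loc}$.

All these local bounds are uniform in $\operatorname{Re}z$. They are also uniform along a strongly convergent sequence $\psi_n$, because then $\sigma_n\to\sigma$ vaguely.

**Step II: the kernel $\rho_{z,z'}(\lambda)$ has rank at most one.** If $\psi\in C_c^\infty$, then $u\in L^1\cap L^2$. Multiplication by $|u|^{1/2}$ is Hilbert–Schmidt from $H^1_+$ to $L^2$, so $(L_u+\kappa)^{-1}-(\mathrm D+\kappa)^{-1}$ is of trace class. By the Kuroda–Birman theorem [RS, Theorem XI.9], the absolutely continuous part of $L_u$ is unitarily equivalent to $\mathrm D$, which has multiplicity one.

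For general $\psi$, take $\psi_n\in C_c^\infty$ converging to $\psi$. The kernels $\rho^n_{z,z'}$ converge weakly and are bounded in $W^{1,1}_{\rm loc}$. They therefore converge in $L^2_{\rm loc}$, and the $2\times2$ minors vanish in the limit.

**Step III: the rank is never zero.** Let $z=x+i$ with $x\to\infty$. Since $\psi(\cdot+x)\rightharpoonup0$, Proposition 2.2(b) gives $\rho_{z,z}\to e^{-2\lambda}$ in distributions. By (3.5), locally,
$$|\rho_{z,z}'|\le C+C(d\sigma/d\lambda)^{1/2}|w_z|,$$
with $w_z$ bounded in $L^2_{\rm loc}$. The family is thus equicontinuous and converges locally uniformly. So each compact interval $J\subset(0,\infty)$ admits a point $z_0$ with $\rho_{z_0,z_0}>0$ on $J$.

**Step IV: the frame.** On $J$ put $a_z=\rho_{z,z_0}\rho_{z_0,z_0}^{-1/2}$, so that $\rho_{z,z'}=a_z\bar a_{z'}$. The map $E(J)K_z\mapsto\bar a_z$ extends to an isometry $\mathcal F$ from the range of $E(J)$ into $L^2(J,d\lambda/2\pi)$, and $\mathcal F$ diagonalizes $L$. With $\beta=(\lambda+\kappa)\mathcal FE(J)m$, we obtain (3.2) and the formula for $\sigma$.

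By (3.5), the defect $\epsilon_z=a_z'-iza_z+\bar\beta w_z/(2\pi\lambda)$ satisfies $\epsilon_z\bar a_{z'}+a_z\bar\epsilon_{z'}=0$. Hence $\epsilon_z=i\theta a_z$ with $\theta\in L^1(J)$ real and independent of $z$. The pair $(e^{-i\int\theta}a,e^{i\int\theta}\beta)$ then satisfies (3.3).

Two pairs satisfying (3.2) on $J$ differ by an absolutely continuous unimodular factor, and (3.3) forces this factor to be constant. This proves uniqueness, and allows us to exhaust $(0,\infty)$ by intervals $J$. ∎

*Proof of Proposition 3.3.* In both cases Lemma 3.4 applies uniformly for large $n$. So $w^n_z$ is bounded in $L^2_{\rm loc}$, and $a^n_z$ is bounded in $W^{1,1}_{\rm loc}$ by (3.3). We also have $\|a_z^n-a^n_{z'}\|_{L^2(d\lambda/2\pi)}\le\|K_z-K_{z'}\|_2$. A diagonal subsequence of $a^n_z$ therefore converges in $L^2_{\rm loc}$ for every $z$.

The contractions $\mathcal F_n:K_z\mapsto\bar a^n_z$ then converge pointwise, as maps from $L^2_+$ to $L^2_{\rm loc}$. In the first case $m_n\to m$, so $\beta_n=(\lambda+\kappa)\mathcal F_nm_n$ converges in $L^2_{\rm loc}$. In the second case this is assumed.

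By Proposition 2.2(b), $\mu^n_{z,z'}$ and $\nu^n_z$ converge vaguely, which gives (3.2). For a test function $\chi$, we have $\int\chi(w_z-1)=\langle m,F(L)K_z\rangle$ with $F$ bounded and continuous. Thus $w^n_z\rightharpoonup w_z$ in $L^2_{\rm loc}$, and (3.3) passes to the limit. ∎

## 4 The inverse spectral problem

For $d\in\mathcal D$, let $\tau=\mathbf 1_{\lambda>0}\frac{d\lambda}{2\pi}+\sum_j\delta_{\lambda_j}$. Let $b$ be the function equal to $\beta$ on $(0,\infty)$ and to $b_j$ at $\lambda_j$. For $y>0$, the function $e_y=\sqrt{4\pi y}\,e^{-\lambda y}\mathbf 1_{\lambda>0}$ is a unit vector of $L^2(\tau)$.

Let $\delta$ be the absolute constant of Lemma 4.4 below. The equation $\mathcal H_\varkappa(d)+\varkappa^{-1}=\delta$ has a unique root $\varkappa>|\lambda_1|$, and we set $y(d)=\delta/\varkappa$. This function is continuous on $\mathcal D$ and depends only on $|\beta|$ and the $\lambda_j$.

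**Proposition 4.1.** *For a frame with datum $d$, and $y=y(d)$, the number $\langle a_{iy},e_y\rangle$ is nonzero. Call its argument the phase of the frame. If frames of $\psi$ and $\tilde\psi$ have the same datum and the same phase, then $\psi=\tilde\psi$ and the frames coincide.*

**Proposition 4.2.** *Every regular $d\in\mathcal D_\kappa$ is the datum of a frame of phase zero of some $\psi\in H^1$.*

### 4.1 Uniqueness

For $A=(a,c)\in L^2(\tau)\times\mathbb C$, put $W_A(k)=c+\int\frac{ba\,d\tau}{\lambda-k}$. We say that $A$ is a *solution at $z$* if $a\in W^{1,1}_{\rm loc}(0,\infty)$ and (3.1), (3.3) hold with $W_A$, $a(\lambda_j)$, $a$ in place of $W_z$, $\varphi_j(z)$, $a_z$. These conditions are linear. A frame with datum $d$ provides the solutions $A_z=(a_z,1)$, where $a_z(\lambda_j)=\varphi_j(z)$.

**Lemma 4.3.** *If $A$ and $\tilde A$ are solutions at $z$ and $z'$, then the limit*
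$$p(A,\tilde A)=-\frac1{2\pi}\lim_{\varepsilon\downarrow0}i\varepsilon\,W_A(i\varepsilon)\overline{W_{\tilde A}(-i\varepsilon)}$$
*exists. With $\zeta=z-\bar z'$,*
$$W_A(k)\overline{W_{\tilde A}(\bar k)}+2\pi k(\partial_k-i\zeta)\int\frac{a\bar{\tilde a}\,d\tau}{\lambda-k}=c\bar{\tilde c}+2\pi i\zeta\langle a,\tilde a\rangle-\frac{2\pi p(A,\tilde A)}k.\tag{4.1}$$

*Proof.* Let $\Delta(k)$ be the left side. It has no jump on $(0,\infty)$ by (3.3), and no pole at $\lambda_j$ by (3.1). Hence $\Delta=\sum_{n\in\mathbb Z}\Delta_nk^n$ on $\mathbb C\setminus\{0\}$.

We have $|\Delta(k)|\le C(1+|k|)^2|\operatorname{Im}k|^{-2}$. On the circle $|k|=r$, we have $|1-r^2k^{-2}|=2|\operatorname{Im}k|/r$. Cauchy's inequalities for $(1-r^2k^{-2})^2\Delta$ therefore give
$$|\Delta_n-2r^2\Delta_{n+2}+r^4\Delta_{n+4}|\le C(1+r)^2r^{-n-2}.$$
Letting $r\to0$ and $r\to\infty$ shows that only $\Delta_{-2},\Delta_{-1},\Delta_0$ can be nonzero.

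These coefficients are computed by dominated convergence along the imaginary axis. At $0$, where $\tau$ has no atom, we find $\Delta_{-2}=0$ and $\Delta_{-1}=-2\pi p$. At infinity we find $\Delta_0$. ∎

The same limit defines $p$ on the linear span of all solutions. It is Hermitian, by the symmetry of (4.1). Its product structure gives $|p(A,\tilde A)|^2=p(A,A)p(\tilde A,\tilde A)$, so $p$ is semidefinite.

For a frame, (2.3) gives $p(A_z,A_{z'})=\mu_{z,z'}\{0\}$. It follows that $p\ge0$ on the span of the solutions provided by frames with datum $d$. Indeed, if $p\le0$ there, then it vanishes on the generators and hence identically.

Whenever $p\geq 0$ we use the notation
$$(A|\tilde A)=\langle a,\tilde a\rangle+p(A,\tilde A),\qquad|A|^2=(A|A),\qquad\mathfrak n_y(A)^2=|A|^2-|\langle a,e_y\rangle|^2 .$$
On the span just described, $|\cdot|$ and $\mathfrak n_y$ are Hilbert seminorms. Within one frame, $(A_z|A_{z'})=\langle K_{z'},K_z\rangle$.

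**Lemma 4.4.** *There is an absolute constant $\delta>0$ with the following property. Suppose that $\varkappa>|\lambda_1|$, $\mathcal H_\varkappa(d)\le\delta$ and $0<\varkappa y\le\delta$. Then every solution $A$ at $iy$ with $p(A,A)\ge0$ satisfies*
$$\mathfrak n_y(A)^2\le10^{-4}\Big(|A|^2+\frac{|c|^2}{4\pi y}\Big).$$

*Proof.* The statement is invariant under dilation of $\lambda$, so we take $y=1$. If it is false, there are counterexamples $(d_n,A_n)$ with $\delta_n\to0$, normalized by $|A_n|^2+|c_n|^2/4\pi=1$. Write $p_n=p(A_n,A_n)$.

Fix any $t>0$. Since $\lambda_1^n\to0$ and $\mathcal H_t(d_n)\to0$, we have $W_{A_n}(-t)-c_n\to0$. At $k=-t$, identity (4.1) becomes
$$\int\frac{t|a_n|^2}{(\lambda+t)^2}\,d\tau_n+\frac{p_n}t=2\int\frac{\lambda|a_n|^2}{\lambda+t}\,d\tau_n+o(1).$$
The right side is at most $2+o(1)$, and the left side is at most $4/t$ for large $n$. Therefore
$$p_n+\int_{\lambda\le t}|a_n|^2d\tau_n\le8t+o(1),\qquad\int_{\lambda\ge t}|a_n|^2d\tau_n\le\frac4t+o(1).\tag{4.2}$$

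By (4.1) and Lemma 3.4, $a_n$ is locally bounded on $(0,\infty)$, so $w_n$ is bounded in $L^2_{\rm loc}$. Since $\beta_n\to0$ in $L^2_{\rm loc}$, (3.3) gives $a_n'+a_n\to0$ in $L^1_{\rm loc}$. A subsequence thus converges locally uniformly to a multiple $\alpha e_1$.

By (4.2), $\mathfrak n_1(A_n)^2\le\|a_n-\alpha e_1\|^2+p_n\to0$, a contradiction. ∎

*Proof of Proposition 4.1.* Put $A=\sqrt{4\pi y}\,A_{iy}$ and $\alpha=\sqrt{4\pi y}\,\langle a_{iy},e_y\rangle$. Then $|A|=1$, and Lemma 4.4 gives $\mathfrak n_y(A)\le0.02$. Hence $|\alpha|\ge0.99$.

Let $\tilde A,\tilde\alpha$ come from the second frame. The solution $Z=A-\tilde A$ has $c=0$, so Lemma 4.4 gives $\mathfrak n_y(Z)\le0.02|\alpha-\tilde\alpha|$. Since $\alpha$ and $\tilde\alpha$ have the same argument,
$$|\alpha-\tilde\alpha|\,(|\alpha|+|\tilde\alpha|)=|\mathfrak n_y(A)^2-\mathfrak n_y(\tilde A)^2|\le0.04\,\mathfrak n_y(Z).$$
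Thus $\alpha=\tilde\alpha$ and $Z=0$.

Now let $y'<y$ be so close to $y$ that $\mathfrak n_{y'}(A)\le0.03$, and put $Z'=A_{iy'}-\tilde A_{iy'}$. The two frames have the same Gram matrix and $A=\tilde A$, so $(Z'|A)=0$. On the other hand, Lemma 4.4 gives $\mathfrak n_{y'}(Z')\le0.01|Z'|$. Separating the components along $e_{y'}$, we get $|(Z'|A)|\ge0.9|Z'|$. Hence $Z'=0$.

Since $W_z(-\kappa)=1+m(z)$, the holomorphic functions $m$ and $\tilde m$ agree on a segment. So $\psi=\tilde\psi$. Two frames of $\psi$ with the same phase coincide, by Proposition 3.2. ∎

### 4.2 The associated operator

*Proof of Proposition 4.2.* Let $d$ be regular and $|\vartheta|=1$. On $L^2(\tau)$, let $\Lambda$ be multiplication by $\lambda$, and put $v=b/\lambda$. Define the bounded operator
$$Bg(\lambda)=\frac{i\,b(\lambda)}{2\pi}\,\mathrm{p.v.}\!\int_{\lambda'\ne\lambda}\frac{(\bar vg)(\lambda')}{\lambda'-\lambda}\,d\tau(\lambda')+\sum_j\mathbf 1_{\lambda=\lambda_j}\Big(\gamma_j-\frac i{2|\lambda_j|}\Big)g(\lambda_j).$$
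For $\beta=0$ this is the inverse spectral matrix of [S]. On $\mathcal V=H^1(0,\infty)\oplus\mathbb C^N$, with $g'=0$ at the $\lambda_j$, set
$$\tilde Gg=ig'+Bg+\frac{i\vartheta}{2\pi}g(0)v,\qquad\tilde I(g)=\vartheta g(0)-\langle g,v\rangle .$$
The kernel of $B$ gives $B-B^*=-\frac i{2\pi}\langle\cdot,v\rangle v$. So $(\tilde G,\tilde I)$ satisfies the second identity of (1.3). If $g,\Lambda g\in\mathcal V$, the relation $b_j^2=-2\pi\lambda_j$ also gives
$$[\tilde G,\Lambda]g=ig-\frac i{2\pi}\tilde I(g)\,b,\qquad\tilde I(\Lambda g)=-\langle g,b\rangle .\tag{4.3}$$

**Step I: $\tilde G$ is unitarily equivalent to $G$.** As a map $\mathcal V\to L^2(\tau)$, $\tilde G-z$ is a compact perturbation of $i\partial_\lambda-z$. Its index is $0$ for $\operatorname{Im}z>0$ and $1$ for $\operatorname{Im}z<0$. The closed symmetric operator $X=\tilde G|_{\ker\tilde I}$ therefore has the same deficiency indices as $G^*$, and $X^*=\tilde G$. The Wold decomposition of its Cayley transform gives $X\cong G^*\oplus X_0$ with $X_0$ self-adjoint.

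Suppose that $\mathbf D(X_0)$ contains a unit vector $g_0$. Put $g=e^{-i\eta X_0}g_0$, $R=(\Lambda+\varkappa)^{-1}$ with $\varkappa$ large, and $F(\eta)=\langle Rg,g\rangle>0$. By (4.3),
$$F'=i\langle[\tilde G,R]g,g\rangle=\|Rg\|^2-\frac{|\langle Rg,b\rangle|^2}{2\pi\varkappa}\ge\frac12F^2 .$$
This is impossible, since $F$ is bounded on $\mathbb R$.

Hence there is a unitary map $\Omega:L^2(\tau)\to L^2_+$ with $\Omega\tilde G=G\Omega$. By (1.3), we can normalize it so that $I\circ\Omega=\tilde I$. Then
$$(\Omega g)(z)=\frac1{2\pi i}\tilde I\big((\tilde G-z)^{-1}g\big),\qquad z\in\mathbb C_+ .\tag{4.4}$$
Define $u=u(d,\vartheta)=2\operatorname{Re}\Omega b$.

**Step II: $\Omega\Lambda\Omega^*=L_u$.** Let $g$ have bounded support. Then so does $h=(\tilde G-z)^{-1}g$, because $ih'=zh$ has no nonzero square integrable solution near infinity. With $F=\Omega g$, we have $\Omega h=\frac{F-F(z)}{x-z}$.

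By (4.3), $(\tilde G-z)\Lambda h=\Lambda g+ih-\frac i{2\pi}\tilde I(h)b$. Apply $\Omega$ and evaluate at $z$:
$$(\Omega\Lambda g)(z)=-iF'(z)-F(z)\Pi u(z)-\frac{\langle\Omega h,\Pi u\rangle}{2\pi i}=\langle F,L_uK_z\rangle .$$
The $K_z$ span a core of $L_u$, and these functions $g$ form a core of $\Lambda$. The claim follows.

In particular $u=\mathcal B_\kappa(\psi)$ for some $\psi\in H^1$. Also $\Pi u\in\mathbf D(L_u^2)$, so $u\in H^2$.

**Step III: the frame.** Put $a_z=\overline{\Omega^*K_z}$. Then (3.2) holds, and (4.4) says
$$\int a_z\,(\tilde G-z)g\,d\tau=\frac{\tilde I(g)}{2\pi i},\qquad g\in\mathcal V .$$
Taking $g\in C_c^\infty(0,\infty)$ gives (3.3). The eigenfunctions $\varphi_j=\Omega\mathbf 1_{\lambda_j}$ satisfy $\operatorname{Re}\langle G\varphi_j,\varphi_j\rangle=\gamma_j$. So we have a frame with datum $d$.

Taking $g$ supported near $0$ gives $a_z(0^+)=\vartheta W_z(0)$. Since $W_z(0)=1+(\Omega v)(z)$ is not identically zero, the frame determines $\vartheta$.

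The phase of the frame is continuous in $\vartheta$ by (4.4), and injective in $\vartheta$ by Proposition 4.1. A continuous injection of the circle into itself is onto, so the phase vanishes for some $\vartheta$. ∎

## 5 The generalized action–angle coordinates

Let $\Phi^0_\kappa(\psi)$ be the datum of the unique frame of $\psi$ of phase zero. Let $\mathcal R$ be the set of $\psi$ for which this datum is regular.

**Proposition 5.1.** *$\Phi^0_\kappa:H^{1/2}\to\mathcal D_\kappa$ is a homeomorphism.*

**Proposition 5.2.** *For regular $d$, the function $t\mapsto u(\mathcal T_td,\vartheta)$ solves (1.1). The resulting flow on $\mathcal R$ extends to a jointly continuous flow $\mathcal S_t$ on $H^{1/2}$. The data $\Phi_\kappa^0(\mathcal S_t\psi)$ and $\mathcal T_t\Phi^0_\kappa(\psi)$ differ only by a unimodular constant in $\beta$.*

We prove these statements and then deduce Theorems 1 and 2.

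### 5.1 The homeomorphism property

*Proof of Proposition 5.1.* We use the following observation twice. Suppose that $\psi_n\rightharpoonup\psi$, and that the eigenvalues of $L_n$ converge in $\ell^1$ to those of some datum, say $(\lambda_j)$. By Proposition 2.2(b) and Vitali's theorem, $W^n_z\to W_z$ locally uniformly on $\{\operatorname{Re}k<0\}\setminus\{\lambda_j\}$. By the maximum principle, $(\lambda^n_j-k)W_z^n(k)$ converges uniformly near $\lambda_j$. So the two coefficients displayed in (3.1) converge to the corresponding Laurent coefficients of $W_z$.

**Continuity.** Let $\psi_n\to\psi$. After extraction, the frames of phase zero converge to a frame of $\psi$, by Proposition 3.3. Let $d$ be its datum.

The measures $\sigma_n/(\lambda+\kappa)$ converge vaguely, their total masses $\mathcal E_\kappa(\psi_n)$ converge, and $\sigma\{0\}=0$. On $(0,\infty)$ this yields convergence of the weighted norm of $\beta_n$, hence strong convergence of $\beta_n$. On $(-\infty,0)$ it yields $\sum_j|\lambda^n_j|\to\sum_j|\lambda_j|$, and vague convergence of the counting measures $\sigma_n/(2\pi|\lambda|)$. So the eigenvalues converge in $\ell^1$.

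By the observation, $\gamma_j^n\to\gamma_j$. Thus $\Phi^0_\kappa(\psi_n)\to d$. Since $y(d)$ is continuous, the limiting frame has phase zero, and $d=\Phi_\kappa^0(\psi)$.

**Properness.** Let $\Phi^0_\kappa(\psi_n)\to d$ in $\mathcal D_\kappa$. By (3.4) and Proposition 2.1(b), we may assume $\psi_n\rightharpoonup\psi$. By Proposition 3.3, we may assume that the frames converge to a frame of $\psi$, whose function $\beta$ is that of $d$.

By the observation, every negative eigenvalue of $L$ is one of the $\lambda_j$ of $d$. Moreover (3.1) holds at each $\lambda_j$, with the $\gamma_j$ of $d$ and with $\lim\varphi^n_j(z)$ in place of $\varphi_j(z)$. If $\lambda_j$ were not an eigenvalue, this limit would vanish, and (3.1) would give $W_z(\lambda_j)=0$ for all $z$. That contradicts $m_{\lambda_j}\in L^2_+$.

So the limiting frame has datum $d$ and, as before, phase zero. Now (3.4) gives $\mathcal E_\kappa(\psi_n)\to\mathcal E_\kappa(\psi)$, and $\psi_n\to\psi$ by Proposition 2.1(c).

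The map $\Phi^0_\kappa$ is thus continuous and proper. It is injective by Proposition 4.1, and has dense range by Proposition 4.2. It is therefore a homeomorphism. ∎

### 5.2 The Benjamin–Ono flow

We use Gérard's explicit formula [G]. For $u_0\in H^2$, the solution of (1.1) satisfies
$$\Pi u(t,z)=\frac1{2\pi i}I\big((G-2tL_{u_0}-z)^{-1}\Pi u_0\big),\qquad z\in\mathbb C_+ .\tag{5.1}$$

*Proof of Proposition 5.2.* Let the index $t$ refer to the construction of Section 4.2 for $(\mathcal T_td,\vartheta)$. Let $U_t$ be multiplication by $e^{it\lambda^2}$ on $(0,\infty)$ and by $1$ at the $\lambda_j$. On $\mathcal V\cap\mathbf D(\Lambda)$,
$$U_t^{-1}\tilde G_tU_t=\tilde G_0-2t\Lambda,\qquad\tilde I_tU_t=\tilde I_0 .$$
The unitary operator $V=\Omega_tU_t\Omega_0^*$ intertwines $L_{u_0}$ with $L_{u_t}$ and maps $\Pi u_0$ to $\Pi u_t$. It satisfies
$$\langle(G-2tL_{u_0}-z)g,V^*K_z\rangle=\frac{I(g)}{2\pi i},\qquad g\in\mathbf D(G)\cap H^1_+ .\tag{5.2}$$
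The choice $g=\Omega_0U_t^{-1}(\tilde G_t-z)^{-1}U_tb$ shows that $\Pi u_t$ is given by (5.1). So $u_t$ solves (1.1).

Let $\psi_n\in\mathcal R$ converge to $\psi$, and let $t_n\to t$. It suffices to show that $\mathcal S_{t_n}\psi_n$ converges, since the other assertions then follow by density. This sequence is precompact by Proposition 5.1. The value at $z$ of its function $m$ is $\langle m_n,V_n^*K_z\rangle$. So we only need to show that $V_n^*K_z$ has a single weak limit point.

Let $h$ be the difference of two such limit points. Fix $\varkappa\ge\kappa$ and $g\in\mathbf D(G)$, and apply (5.2) to $(L_n+\varkappa)^{-1}g$. By (2.2) we can pass to the limit. With $R=R_{-\varkappa}$ and $\ell=m_{-\varkappa}$, we get
$$\langle Gg,Rh\rangle-i\langle R^2g,h\rangle+\frac{i\big(I(g)+\langle g,\ell\rangle\big)}{2\pi\varkappa}\langle\ell,h\rangle-\langle(2tL+z)Rg,h\rangle=0 .$$

Taking $g\in\ker I$ shows that $h_\varkappa=\varkappa Rh$ lies in $\mathbf D(G)$. Since $I$ is unbounded on $L^2_+$, (1.3) then gives $I(h_\varkappa)=\langle h,\ell\rangle$. Now take $g=\varkappa h_\varkappa$. The imaginary part of the identity yields
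$$\operatorname{Im}z\,\|h_\varkappa\|_2^2\le C\|\ell\|_2^2\|h\|_2^2 .$$
As $\varkappa\to\infty$, we have $h_\varkappa\to h$ and $\ell\to0$. Hence $h=0$. ∎

*Proof of Theorem 1(a) and (b).* We remove the constant phase by choosing a reference time on each orbit, as in [FR, Section 13].

For $\beta\ne0$, let $F_d$ be the Fourier transform of $r\mapsto\mathbf 1_{r>0}\,e^{-r}r^{-1/4}\beta(\sqrt r)$. Let $t(d)$ be the unique root $t$ of
$$\int\arctan(\xi-t)|F_d(\xi)|^2d\xi=0.$$
The function $t(d)$ is continuous, and $t(\vartheta\cdot\mathcal T_{t'}d)=t(d)+t'$. With $d=\Phi^0_\kappa(\psi)$, set
$$\Phi_\kappa(\psi)=\mathcal T_{t(d)}\Phi^0_\kappa(\mathcal S_{-t(d)}\psi)\quad\text{if }\beta\ne0,\qquad\Phi_\kappa(\psi)=d\quad\text{if }\beta=0 .$$
Then $\Phi_\kappa\mathcal S_t=\mathcal T_t\Phi_\kappa$.

On $\{\beta\ne0\}$, this map has the continuous inverse $d\mapsto\mathcal S_{t(d)}(\Phi^0_\kappa)^{-1}\mathcal T_{-t(d)}d$. It differs from $\Phi^0_\kappa$ only by a unimodular factor in $\beta$, so it and its inverse are also continuous where $\beta=0$. Thus $\Phi_\kappa$ is a homeomorphism, and (a) is (3.4).

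For $u\in L^2$, the frames depend only on $L_u$ and $\Pi u$. The flow $\Phi^0_\kappa\mathcal S_t(\Phi^0_\kappa)^{-1}$ is independent of $\kappa$ on regular data, hence on all data. So $\Phi(u)$ is independent of $\kappa$.

For $u\in\mathcal U_N$, $\Pi u$ is a combination of eigenfunctions [S], so $\beta=0$. The formula for $\gamma_j$ in Proposition 3.1 is the definition used in [S]. This proves (b). ∎

### 5.3 The Sobolev scale

*Proof of Theorem 2 and of Theorem 1(c).* Let $u_n\in L^2$ and $d_n=\Phi(u_n)$. We claim that, for $s>-\frac12$,
$$(u_n)\text{ converges in }H^s\iff(d_n)\text{ converges in }\mathcal D^s.\tag{5.3}$$
Recall that $\sigma_n$ is the spectral measure of $\Pi u_n$ for $L_{u_n}$.

**The case $-\frac12<s<0$.** For $M>2|\lambda_1|$,
$$\int_M^\infty\varkappa^{2s}\mathcal H_\varkappa(d)\,d\varkappa\simeq_s\int(\lambda+M)^{2s}d\sigma .\tag{5.4}$$
Let $H^s_\varkappa$ carry the Fourier weight $(|\xi|+\varkappa)^s$. We use the product estimate of [KLV] (see also [BKV, Section 2]):
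$$\|ug\|_{H^s_\varkappa}\le C_s\varkappa^{-\frac12-s}\|u\|_{H^s_\varkappa}\|g\|_{H^{s+1}_\varkappa},\qquad\varkappa\ge1 .$$

Suppose that $u_n$ converges in $H^s$. For large $\kappa$, a Neumann series shows that $m_n$ converges in $H^{1+s}_+$ and that $\|m_n\|_\infty\le\frac12$. So $\psi_n=\log|1+m_n|^2$ converges in $H^{1/2}$, and $d_n$ converges in $\mathcal D$.

By duality and interpolation, the product estimate also gives $L_{u_n}+\varkappa\ge\frac12(\mathrm D+\varkappa)$ for large $\varkappa$. Hence (5.4) is at most $C\int(|\xi|+M)^{2s}|\hat u_n|^2$, which tends to $0$ uniformly in $n$ as $M\to\infty$. So $d_n$ converges in $\mathcal D^s$.

Conversely, suppose that $d_n$ converges in $\mathcal D^s$. For large $\kappa$, $\psi_n$ converges in $H^{1/2}$, so $u_n$ converges in $H^{-1}$. Proposition 2.1 gives $\|\mathcal B_1(\psi)\|^2_{H^{-1}}\le C\mathcal E_1(\psi)$ when $\mathcal E_1(\psi)\le1$. Rescaling this and using (3.4), we get
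$$\int_{|\xi|\le\varkappa}|\hat u_n|^2\,d\xi\le C\varkappa\,\mathcal H_\varkappa(d_n)$$
for all large $\varkappa$, uniformly in $n$. Multiply by $\varkappa^{2s-1}$ and integrate over $\varkappa>M$. This bounds $\int_{|\xi|>M}|\xi|^{2s}|\hat u_n|^2$ by a multiple of (5.4), which tends to $0$ uniformly in $n$. So $u_n$ converges in $H^s$.

**The case $s\ge0$.** Convergence at the level $s=-\frac14$ is already settled. It remains to compare boundedness, and uniform smallness of the tails, on the two sides of (5.3). Boundedness for $s=0$ follows from $\|\Pi u\|_2^2=\sigma(\mathbb R)$. We proceed by induction, and assume that $u_n$ is bounded in $H^r$, where $r=\max(0,s-\frac12)$.

For large $\kappa$ and $0\le\theta\le r$, the maps $L_{u_n}+\kappa:H^{\theta+1}_+\to H^\theta_+$ are isomorphisms, with uniform bounds. Interpolation and iteration give
$$\|(L_{u_n}+\kappa)^\theta g\|_2\simeq\|g\|_{H^\theta},\qquad0\le\theta\le r+1,$$
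with equality of domains. The choice $\theta=s$ settles boundedness.

In either scale, a bounded sequence has uniformly small tails at level $s$ exactly when it can be approximated at level $s$, uniformly and arbitrarily well, by sequences bounded at level $r+1>s$. So the two tail conditions are equivalent. This proves (5.3).

**Conclusion.** The set $L^2\cap H^s$ is dense in $H^s$, and regular data are dense in $\mathcal D^s$. So (5.3) gives the homeomorphism. It conjugates the two flows on regular data, hence everywhere by continuity. The case $s=0$ is Theorem 1(c).

**The endpoint.** Suppose that $\lambda_1$ is bounded on $\{u\in L^2:\|u\|_{H^{-1/2}}\le\varepsilon\}$. By duality, $\||g|^2\|_{H^{1/2}}\le C\|g\|^2_{H^{1/2}}$ for all $g\in H^1_+$. Take $\hat g=\xi^{-1}\mathbf 1_{[1,n]}$. The right side is $O(\log n)$. But $\widehat{|g|^2}(\xi)\ge\frac{\log\xi}{4\pi\xi}$ on $[1,n/2]$, so the left side is at least $c(\log n)^{3/2}$. This is a contradiction. ∎

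## 6 The symplectomorphism property

In this section we prove Theorem 3, with $\Psi(d)=u(d,1)$.

Multiplying the continuous component of $L^2(\tau)$ by a constant shows that $u(d,\vartheta)=\Psi(\vartheta\cdot d)$. By Section 4, $\Psi$ therefore maps $\mathcal D_N^{\rm reg}$ onto $\mathcal M_N$, and $\Phi(\Psi(d))$ equals $d$ up to a constant phase.

If $\Psi(d')=\Psi(d)$, then $d'=\vartheta\cdot d$ for some $\vartheta$. When $\beta\ne0$, the frames built from $(d,1)$ and $(d,\vartheta)$ then coincide, so $\vartheta=1$. Hence $\Psi$ is injective. It conjugates the flows by Proposition 5.2. It remains to prove analyticity and the identity $\Psi^*\omega=\omega_{\rm can}$.

### 6.1 Analyticity

Let $\beta$ be supported in a fixed compact subinterval of $(0,M)$, and put $\mathcal K_M=L^2(0,M)\oplus\mathbb C^N$. For $g\in\mathcal K_M$ and $z\in\mathbb C_+$, the function $h=(\tilde G-z)^{-1}g$ lies in $\mathcal K_M$.

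The function $F=\Omega g$ satisfies $\|F\|_{H^1}\le C\|g\|$. Moreover $\Omega h=\frac{F-F(z)}{x-z}$ and $\tilde I(h)=2\pi iF(z)$. The Hardy and Sobolev inequalities give
$$\|h\|+|h(0)|\le C\|g\|,\qquad\text{uniformly in }z\in\mathbb C_+ .$$
A change of $d$ perturbs $\tilde G$ and $\tilde I$ analytically, by operators bounded with respect to $\|h\|+|h(0)|$. By (4.4) and a Neumann series, $\Omega:\mathcal K_M\to L^\infty$ is real analytic in $d$.

Since $b\in\mathbf D(\tilde G^2)$, we may apply (1.3) twice:
$$\Pi u(z)=-\frac{\tilde I(b)}{2\pi i(z+i)}+\frac{(\Omega(\tilde G+i)^2b)(z)-\frac1{2\pi i}\tilde I((\tilde G+i)b)}{(z+i)^2}.$$
The number $\tilde I(b)=-\langle b,v\rangle$ is real. So, on the real line, the real part of the first term is a multiple of $(1+x^2)^{-1}$. Hence $(1+x^2)u\in L^\infty$ depends real analytically on $d$.

### 6.2 The flows of the actions

For real $F\in C_c^\infty(\mathbb R)$, put
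$$H_F=\langle F(L_u)\Pi u,\Pi u\rangle=\frac1{2\pi}\int_0^\infty F|\beta|^2\,d\lambda-2\pi\sum_j\lambda_jF(\lambda_j).$$
Let $X_F$ be the vector field
$$\dot\beta=i\lambda F\beta,\qquad\dot\lambda_j=0,\qquad\dot\gamma_j=-(\lambda F)'(\lambda_j).$$
Then $\omega_{\rm can}(\cdot,X_F)=dH_F$. We show that the same identity holds for $\Psi^*\omega$.

As in Section 5.2, the flow of $X_F$ amounts to replacing $G$ by $G-t(\lambda F)'(L_u)$ in (4.4). So
$$\Pi\dot u(z)=\big((\lambda F)'(L_u)g\big)(z),\qquad g=(G-z)^{-1}\Pi u .$$
By (1.4), it suffices to compute the right side for $F=(\lambda-k)^{-1}$, where $(\lambda F)'(L_u)=-kR_k^2$.

Put $W=1+m_k$ and $W^*=1+\overline{m_{\bar k}}$. The first identity of (2.2) gives $I(R_kg)=-\frac{2\pi i}k\Pi(uW^*)(z)$. The second, evaluated at $z$, then gives
$$-k(R_k^2g)(z)=i\big(km_k+W\,\Pi(uW^*)\big)(z)=\partial_z\Pi(WW^*-1)(z).$$
The last equality follows from $\mathrm DW=\Pi(uW)+km_k$ and from the conjugate of this equation at $\bar k$.

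The function $WW^*-1$ is the $L^2$ gradient of $u\mapsto\langle R_k\Pi u,\Pi u\rangle$. Integrating in $k$, we get $\dot u=\partial_x\nabla H_F$, with $\nabla H_F\in H^1$. Since $\dot u\in L^1$ and $\nabla H_F$ vanishes at infinity, $\omega(h,\dot u)=\int h\nabla H_F$. Thus $\Psi^*\omega(\cdot,X_F)=dH_F$.

### 6.3 A Lagrangian submanifold

The form $\tilde\omega=\Psi^*\omega-\omega_{\rm can}$ is closed, and every $X_F$ lies in its kernel. By Cartan's formula, it is invariant under the flows of the $X_F$.

Consider the data with $\beta$ real and all $\gamma_j=0$. For these, complex conjugation anticommutes with $\tilde G$ and commutes with $\tilde I$. By (4.4), $\overline{\Pi u(z)}=\Pi u(-\bar z)$, so $u$ is even. Since $\omega$ vanishes on pairs of even functions, $\tilde\omega$ vanishes on vectors tangent to this submanifold.

At such a datum, consider a vector for which $\dot\beta$ is a smooth multiple of $\beta$. It is the sum of a vector tangent to the submanifold and of a value of some $X_F$. So $\tilde\omega$ vanishes on pairs of such vectors. By invariance, the same holds for arbitrary $\gamma_j$ and for $\beta=e^{i\theta}\beta_0$, with $\theta$ and $\beta_0$ real and smooth.

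Finally, take any regular datum and any two tangent vectors. Choose a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on the supports involved. The range of $\beta$ has measure zero in $\mathbb C$, so there are arbitrarily small $\varepsilon\in\mathbb C$ for which $\beta+\varepsilon$ has no zero. The preceding paragraph applies at $\chi(\beta+\varepsilon)$ to the two given vectors. Letting $\varepsilon\to0$ gives $\tilde\omega=0$. This completes the proof of Theorem 3. ∎
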